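\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\GGE}{\mathrm{GGE}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

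\title{Generalized thermalization for the Toda chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Toda chain on a ring of $N$ sites we consider the uniform measure on a single invariant torus. We show that it converges locally, as $N\to\infty$, whenever the conserved densities converge and their limits satisfy a growth condition. The limit depends on these densities only. This proves the generalized Gibbs ensemble hypothesis for the Toda chain, with time sent to infinity before the volume. For ergodic initial data with absolutely continuous marginals and exponential moments, the long-time law of every local observable agrees in the thermodynamic limit with its law in any generalized canonical or microcanonical ensemble having the same conserved densities. For data of finite entropy the limit is a state of maximal entropy.

We also prove that an ergodic law on bounded Jacobi matrices which is invariant under the shift and the Toda hierarchy, and has finite mean stretch, is determined by that stretch and its density of states. The proofs use ratios of determinants along a rooted path, resembling those in the tree models of Gyotoku, Sasada and Weso\l owski. Comparing the two extreme roots gives a determinantal formula for all joint moments of the root variable.
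\end{abstract}

\maketitle

\section{Introduction and Main Results}

An integrable system is said to thermalize in the generalized sense if, in large volume, the long-time averages of its local observables are given by a generalized Gibbs ensemble (GGE), a state of maximal entropy with the initial values of all local conserved densities. The assertion that this happens is the GGE hypothesis of \cite{RDYO}; see \cite{VR} for a survey. In a classical system a typical trajectory fills a Liouville torus, so the question is whether one torus looks locally like the GGE; see \cite{Yuz}. The usual equivalence of ensembles does not answer it, since the number of constraints is half the dimension of the phase space.

Relaxation to equilibrium is classical for the ideal gas, hard rods and harmonic crystals \cite{LL,SpoBook}, where the motion reduces explicitly to free motion. For the Toda chain, the GGEs were constructed in \cite{SpoGGE}, and large deviations of their spectrum were obtained in \cite{GM,GGKL}. Recently, effective velocities, current fluctuations and the hydrodynamic limit were established in \cite{Agg,AN1,AN2}. These results concern the spectrum, the quasiparticles and the conserved fields. To our knowledge, the hypothesis has remained open for general local observables. A related problem is the convergence in law of the finite-gap potentials with random phases by which a soliton gas is defined \cite{El,Suret}.

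Let $\cX=(\R^2)^{\Z}$ carry the product topology. For a point $(r_x,b_x)_{x\in\Z}$ put $a_x=e^{-r_x/2}$, and identify the point with the Jacobi matrix
\[
(L\psi)(x)=a_x\psi(x+1)+b_x\psi(x)+a_{x-1}\psi(x-1).
\]
Here $r_x$ is the stretch of a bond and $-b_x$ is a momentum. The Toda equations are
\begin{equation}\label{toda}
\dot r_x=b_x-b_{x+1},\qquad \dot b_x=a_x^2-a_{x-1}^2 .
\end{equation}
Their integrable structure has two ingredients.
\begin{enumerate}
\item \emph{The Toda hierarchy} consists of the flows
\[
\partial_kL=[B_k,L],\qquad (B_k)_{xy}=\tfrac12\sgn(y-x)(L^k)_{xy},\qquad k\ge1 .
\]
The first flow is \eqref{toda}, and $\partial_kr_x=(L^k)_{xx}-(L^k)_{x+1,x+1}$.
\item \emph{The conserved densities} are the spatial averages of $r_0$ and of $u_k:=(L^k)_{00}$, $k\geq1$. We call a shift-invariant law on $\cX$ \emph{regular} if $\E|r_0|<\infty$ and $\E e^{c(a_0+|b_0|)}<\infty$ for some $c>0$. Its \emph{parameters} are the stretch $\nu=\E r_0$ and the density of states $\rho$, the probability measure with moments $\E u_k$. Convergence of parameters always means convergence of $\nu$ and of every moment of $\rho$.
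\end{enumerate}
By Jensen's inequality, $a_0^{2k}$ and $b_0^{2k}$ are at most $u_{2k}$. Also, $u_{2k}$ is a sum of at most $3^{2k}$ products of $2k$ entries. Hence the exponential moment condition above holds if and only if $\rho$ has an exponential moment.

The main goal of this paper is to prove the GGE hypothesis for \eqref{toda}. The method has a parallel in \cite{GSW}. There a polynomial attached to a tree is factorized, for every choice of root, into ratios of the polynomials of descendant subtrees. A change of root acts locally, a triangular Jacobian gives integrals in closed form, and a law is identified by comparing the rootings at the leaves. We factorize $\det(z-L)$ on a path, where the ratios are the Matsumoto--Yor maps of \cite{MW}. On a torus the ratios are not independent, as they are in \cite{GSW}. However, comparing the two extreme roots still produces a triangular Jacobian, and the resulting determinantal identity takes the place of independence.

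Other ingredients also have precedents. Averages over finite-gap tori were written as determinants of abelian integrals in \cite{FFM}. The reduction of observables to such determinants modulo total derivatives goes back to \cite{BBS,NS}. Subharmonicity of Lyapunov exponents is from \cite{CS}. Lemma \ref{comparison} is a uniqueness statement for a weak form of the collision rate ansatz \cite{El,SpoColl}. It resembles the fact that one solution determines the limit of Dirichlet problems in perforated domains \cite{DMG}.

Subsection 1.1 recalls the two basic examples, and Subsection 1.2 states the results. Section 2 introduces the rooted variables and a height function. Section 3 proves the determinantal formula, and Section 4 the characterization. Section 5 deduces thermalization and the maximal entropy property.

\subsection{Periodic prototypes}
We use the following known facts. The first two are in \cite[Ch.~12]{Tes}.
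\begin{enumerate}
\item[(T1)] On bounded Jacobi matrices the flows are global and smooth. They preserve $\|L\|$, and commute with each other and with the shift.
\item[(T2)] The equation $\partial_k\psi=B_k\psi$ carries solutions of $L\psi=z\psi$ to solutions for the evolved matrix. It preserves Wronskians and, for $z\notin\R$, square summability at $+\infty$ or at $-\infty$.
\item[(T3)] The set $\cT(L)$ of $N$-periodic matrices with the same conserved densities as a given $N$-periodic $L$ is a torus. The hierarchy acts on it transitively by translations \cite{vM}, \cite[Ch.~7--9, 13]{Tes}.
\item[(T4)] For Lebesgue almost every $N$-periodic $L$, the flow \eqref{toda} is uniquely ergodic on $\cT(L)$. This holds because the Hamiltonian is strictly convex in the action variables where these are positive \cite{HK}.
\end{enumerate}

The first prototype is the uniform measure $\mu_L$ on $\cT(L)$. It is the only law on $\cT(L)$ invariant under the hierarchy, so it is also shift invariant. Its parameters are the conserved densities of $L$.

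The second prototype is an \emph{ensemble}. By this we mean a law on the $N$-periodic configurations whose density with respect to $\prod_x dr_x\,db_x$ is a function of the conserved densities. Examples are the microcanonical shells and the canonical GGEs of \cite{SpoGGE}, with density proportional to $\exp(-\tr V(L)-p\sum_xr_x)$, where $L$ is the $N\times N$ periodic Lax matrix. The thermal case $V(\lambda)=\lambda^2/2$ has independent entries, with $b_x$ standard normal and $a_x^2$ gamma distributed with shape $p$.

\subsection{Stationary laws and generalized Gibbs ensembles}

\begin{definition}
A law on $\cX$ is \emph{completely stationary} if it is concentrated on bounded matrices, has $\E|r_0|<\infty$, and is invariant under the shift and all flows of the hierarchy. It is \emph{ergodic} if every function which is almost surely invariant under each of these maps is almost surely constant. A pair $(\rho,\nu)$ with $\nu\in\R$ is \emph{admissible} if $\rho$ has an exponential moment and the pair is a limit of parameters of ergodic completely stationary laws.
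\end{definition}

Under an ergodic completely stationary law, $\|L\|$ is constant, so the law is regular. Each $\mu_L$ is such a law. For $z\notin\R$ define
\begin{equation}\label{defW}
W(z)=\frac{1}{\bigl((z-L)^{-1}\bigr)_{00}},\qquad
P_k(z)=\sum_{i=0}^{k-1}u_i\,z^{k-1-i},\qquad
\Omega_k(z)=\E\bigl[P_k(z)W(z)\bigr],
\end{equation}
where $u_0=1$. The first result gives the joint moments of $W$.

\begin{theorem}\label{direct}
For an ergodic completely stationary law and distinct $z_1,\dots,z_m\in\C\setminus\R$,
\begin{equation}\label{det}
\E\prod_{i=1}^mW(z_i)=\frac{\det\bigl[\Omega_k(z_i)\bigr]_{i,k=1}^m}{\prod_{i<j}(z_j-z_i)} .
\end{equation}
\end{theorem}

The second result says that the parameters determine the law, and do so continuously.

\begin{theorem}\label{charact}
For every admissible pair there is a regular law $\GGE(\rho,\nu)$ with the following property. Every sequence of ergodic completely stationary laws whose parameters converge to $(\rho,\nu)$ converges weakly to $\GGE(\rho,\nu)$.

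In particular, an ergodic completely stationary law with parameters $(\rho,\nu)$ equals $\GGE(\rho,\nu)$, and every completely stationary law is a mixture of such laws.
\end{theorem}

Note that no entropy bound, independence or localization is assumed. The theorem applies to every sequence of tori with converging conserved densities, not only to typical ones. For example, any sequence of tori whose conserved densities tend to the thermal values converges locally to the thermal product law. The theorem also covers finite-gap tori that are not periodic, and so gives the thermodynamic limit of \cite{El} for the Toda chain. The analogous statement for the harmonic chain is false: two macroscopically excited adjacent modes have the same limiting densities as one mode of the same total energy, but a different local law.

For a regular law $\mu$ let $s(\mu)=\inf_n n^{-1}\Ent\bigl((r_x,b_x)_{x=1}^n\bigr)$ be its specific entropy, where $\Ent$ denotes differential entropy. The third result is the GGE hypothesis.

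\begin{theorem}\label{thermal}
Let $\mu$ be a regular shift-ergodic law with absolutely continuous finite-dimensional marginals and parameters $(\rho,\nu)$. Sample from $\mu$, repeat the sites $1,\dots,N$ periodically, and let $L_N(t)$ be the resulting solution of \eqref{toda}. Then $(\rho,\nu)$ is admissible, and the following hold.
\begin{enumerate}
\item[(i)] For every bounded continuous $F:\cX\to\R$, almost surely,
\[
\lim_{N\to\infty}\lim_{T\to\infty}\frac1T\int_0^TF(L_N(t))\,dt
=\lim_{N\to\infty}\lim_{t\to\infty}\E F(L_N(t))=\int F\,d\GGE(\rho,\nu).
\]
\item[(ii)] Every sequence of ensembles whose conserved densities converge in probability to those of $\mu$ converges weakly to $\GGE(\rho,\nu)$.
\item[(iii)] If $s(\mu)>-\infty$, then $\GGE(\rho,\nu)$ has parameters $(\rho,\nu)$, and it has maximal specific entropy among all regular laws with these parameters.
\end{enumerate}
\end{theorem}

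Sequences as in (ii) always exist. One can condition Lebesgue measure on a slowly growing number of densities lying in slowly shrinking windows.

\subsection{Future projects}
Theorem \ref{thermal} sends time to infinity first. We do not prove relaxation in the opposite order, that is, for the infinite chain. Likewise, Theorem \ref{charact} assumes invariance under all flows. It would be interesting to show that invariance under \eqref{toda} and finite entropy already imply this. We have also not decided whether every $\GGE(\rho,\nu)$ is ergodic. Finally, one may try the same argument for the KdV equation and for the lattice dynamics generated by the Yang--Baxter maps of \cite{GSW}.

\section{Rooted variables $\Psi^{(o)}$ and the height function}\label{sec:rooted}

In this section $L$ is bounded and $z\notin\R$. Let $D_I=\det(z-L_I)$, where $L_I$ is the restriction of $L$ to a finite interval $I$. Put
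\[
\Psi^+_x=\lim_{n\to\infty}\frac{D_{[x,n]}}{D_{[x+1,n]}},\qquad
\Psi^-_x=\lim_{n\to\infty}\frac{D_{[-n,x]}}{D_{[-n,x-1]}} .
\]
By Cramer's rule and strong resolvent convergence, the limits exist. Their reciprocals are the $(x,x)$ entries of the resolvents on $[x,\infty)$ and on $(-\infty,x]$. Let $1/W_x$ be the same entry on $\Z$, so that $W_0=W$. Schur complements give
\begin{equation}\label{rec}
\begin{gathered}
\Psi^+_x=z-b_x-\frac{a_x^2}{\Psi^+_{x+1}},\qquad
\Psi^-_x=z-b_x-\frac{a_{x-1}^2}{\Psi^-_{x-1}},\\
W_x=z-b_x-\frac{a_x^2}{\Psi^+_{x+1}}-\frac{a_{x-1}^2}{\Psi^-_{x-1}} .
\end{gathered}
\end{equation}
For a root $o\in\Z$, let $\Psi^{(o)}_x$ equal $\Psi^-_x$, $W_o$ or $\Psi^+_x$ according as $x<o$, $x=o$ or $x>o$. Then \eqref{rec} is the recursion of \cite{MW,GSW} for the Matsumoto--Yor model, with vertex variables $z-b_x$ and edge weights $a_x$. Thus $W$ is the root variable, and $\Psi^\pm$ belong to the roots at $\mp\infty$.

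All these variables, and the ratios $D_{[x,n]}/D_{[x+1,n]}$ and $D_{[-n,x]}/D_{[-n,x-1]}$, have imaginary part of the sign of $\im z$. Their moduli lie between $|\im z|$ and a constant depending on $z$ and $\|L\|$.

The factorization of the determinant gives the Thouless formula.

\begin{lemma}\label{thouless}
For an ergodic completely stationary law, $\E\log|\Psi^\pm_0|=\int\log|z-\lambda|\,\rho(d\lambda)$. Moreover,
\begin{equation}\label{gamma}
\gamma(z):=\nu+2\int\log|z-\lambda|\,\rho(d\lambda)>0,\qquad z\notin\R .
\end{equation}
\end{lemma}

\begin{proof}
We have $D_{[1,n]}=\prod_{x=1}^nD_{[x,n]}/D_{[x+1,n]}$. By shift invariance and bounded convergence, $n^{-1}\E\log|D_{[1,n]}|\to\E\log|\Psi_0^+|$. The mean eigenvalue distribution of $L_{[1,n]}$ has uniformly bounded support, and its moments converge to those of $\rho$. This proves the formula for $\Psi^+$, and the other one is symmetric.

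By \eqref{rec}, $|\im\Psi^+_0|>a_0^2\,|\im\Psi^+_1|/|\Psi^+_1|^2$. Taking expected logarithms gives $\gamma(z)>0$.
\end{proof}

\subsection{Changing the root across an edge}
Let $\psi_\pm$ be the solutions of $L\psi=z\psi$ which are square summable at $\pm\infty$. They do not vanish, and
\[
\frac{\psi_-(x+1)}{\psi_-(x)}=\frac{\Psi^-_x}{a_x},\qquad
\frac{\psi_+(x)}{\psi_+(x+1)}=\frac{\Psi^+_{x+1}}{a_x}.
\]
With the principal logarithm, put
\[
\eta_x=\Log(\Psi^-_x/a_x)+\Log(\Psi^+_{x+1}/a_x).
\]
Moving the root from $x$ to $x+1$ changes two of the rooted variables, and \eqref{rec} gives
\[
\frac{W_x}{\Psi^-_x}=\frac{W_{x+1}}{\Psi^+_{x+1}}=1-e^{-\eta_x}.
\]
Consequently $W_x\psi_-(x)\psi_+(x)$ does not depend on $x$. It is the Wronskian of $\psi_\pm$. The ratio $\psi_-(x)/\psi_+(x)$, which compares the two extreme roots, is multiplied by $e^{\eta_x}$ at each step. By Lemma \ref{thouless}, $\E\re\eta_x=\gamma(z)$.

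\subsection{Moving along the flows}
Write
\[
M_+=\frac{a_0^2}{\Psi^+_1},\qquad M_-=\frac{a_{-1}^2}{\Psi^-_{-1}},\qquad H=M_+-M_-,\qquad g=\frac1W=\sum_{l\ge0}u_lz^{-l-1},
\]
where the expansion holds for $|z|>\|L\|$. Let $\partial(w)=\sum_{k\ge1}w^{-k-1}\partial_k$. Identities in $w$ are identities of formal series in $1/w$.

\begin{lemma}\label{flows}
Let $\psi_\pm$ evolve as in \emph{(T2)}. Then
\begin{align}
\partial_k\log\frac{\psi_-(0)}{\psi_+(0)}&=P_k(z)W(z),\label{dbeta}\\
\partial(w)g(z)&=g(w)g(z)\,\frac{H(z)-H(w)}{w-z},\label{dg}\\
\partial_1H&=\tfrac12\bigl((z-u_1)^2-W^2-H^2\bigr)-u_2+u_1^2 .\label{dH}
\end{align}
Moreover, $\partial_l(P_kW)=\partial_k(P_lW)$ for all $k,l\geq1$.
\end{lemma}

\begin{proof}
For $\pm y\ge0$ we have $((w-L)^{-1})_{0y}=g(w)\varphi_\pm(y)$. Here $\varphi_\pm$ are the square summable solutions at $w$, normalized by $\varphi_\pm(0)=1$, and $\varphi_\pm(y)=O(w^{-|y|})$. For any solution of $L\psi=z\psi$, summation by parts gives
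\begin{align*}
(w-z)\sum_{y\ge1}\varphi_+(y)\psi(y)&=a_0\psi(1)-M_+(w)\psi(0),\\
(w-z)\sum_{y\le-1}\varphi_-(y)\psi(y)&=a_{-1}\psi(-1)-M_-(w)\psi(0).
\end{align*}
Therefore
\begin{equation}\label{Bpsi}
\sum_{k\ge1}w^{-k-1}(B_k\psi)(0)=\frac{g(w)}{2(w-z)}\bigl(a_0\psi(1)-a_{-1}\psi(-1)-H(w)\psi(0)\bigr).
\end{equation}
For $\psi=\psi_\pm$, \eqref{rec} gives $a_0\psi(1)-a_{-1}\psi(-1)=(H(z)\mp W(z))\psi(0)$. Hence
\[
\partial(w)\log\psi_\pm(0)=\frac{g(w)}{2(w-z)}\bigl(H(z)-H(w)\mp W(z)\bigr).
\]
The difference of these two identities is \eqref{dbeta}, because $g(w)/(w-z)=\sum_kP_k(z)w^{-k-1}$. Their sum is \eqref{dg}, because the Wronskian $W\psi_-(0)\psi_+(0)$ is conserved.

Next, $M_+=a_0\psi_+(1)/\psi_+(0)$ and $M_-=a_{-1}\psi_-(-1)/\psi_-(0)$. Differentiating along the first flow gives
\[
\partial_1M_+=M_+(z-b_0-M_+)-a_0^2,\qquad \partial_1M_-=a_{-1}^2-M_-(z-b_0-M_-).
\]
Subtracting, and using $M_++M_-=z-u_1-W$ and $a_0^2+a_{-1}^2=u_2-u_1^2$, we get \eqref{dH}.

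Finally, \eqref{dg} yields
\[
\partial(w')\frac{g(w)W(z)}{w-z}=-g(w)g(w')W(z)\,H[z,w,w'],
\]
where $H[z,w,w']$ is the second divided difference. The right-hand side is symmetric in $w$ and $w'$.
\end{proof}

Let $e=(x,s)$, where $x\in\Z$ and $s=(s_1,s_2,\dots)$ is a finitely supported real sequence. Let $T_eL$ be obtained from $L$ by shifting by $x$ and running the $k$th flow for time $s_k$. By Lemma \ref{flows} there is a unique \emph{height function} $\beta(e,L)$ such that $\beta(0,L)=0$, its increment from $x$ to $x+1$ is $\eta_0(T_eL)$, and its $s_k$-derivative is $(P_kW)(T_eL)$. Indeed, the last assertion of the lemma makes the derivatives compatible with each other, and \eqref{dbeta} makes them compatible with the increments. Thus
\begin{equation}\label{cocycle}
\beta(e+e',L)=\beta(e,L)+\beta(e',T_eL).
\end{equation}

\begin{lemma}\label{lln}
For an ergodic completely stationary law and $e=(x,s)$,
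\[
\frac{\beta(ne,L)}{n}\longrightarrow x\,\E\eta_0+\sum_ks_k\Omega_k(z)\qquad\text{almost surely and in }L^1 .
\]
\end{lemma}

\begin{proof}
The variable $\beta(e,\cdot)$ is integrable, and its mean is the right-hand side. By \eqref{cocycle} and Birkhoff's theorem for $T_e$, the limit exists and has this mean. For any $e'$,
\[
\beta(ne,T_{e'}L)-\beta(ne,L)=\beta(e',T_{ne}L)-\beta(e',L),
\]
which is $o(n)$ in probability. So the limit is invariant under every $T_{e'}$, and hence constant.
\end{proof}

\section{Forward direction: stationarity implies determinantal moments}

\subsection{Proof of Theorem \ref{direct}}
Let $f:\R^m\to\C^m$ have components $f_i(s)=\beta((0,s),L)$, taken at $z=z_i$. The polynomial $P_k$ is monic of degree $k-1$. So the matrix $[P_k(z_i)]$ is the product of the Vandermonde matrix and a unit triangular matrix, and
\begin{equation}\label{jac}
\det\Bigl[\frac{\partial f_i}{\partial s_k}\Bigr]=\prod_{i<j}(z_j-z_i)\,\prod_{i=1}^mW(z_i),
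\end{equation}
with $W$ evaluated at $T_{(0,s)}L$.

The maps $s\mapsto f(ns)/n$ have a common deterministic Lipschitz constant. By Lemma \ref{lln} they converge almost surely at all rational points, and hence locally uniformly, to the linear map with matrix $[\Omega_k(z_i)]$. When uniformly Lipschitz maps converge uniformly, their Jacobian determinants converge weakly \cite[Ch.~8]{Dac}. By multilinearity this also holds for complex components. Therefore the average of \eqref{jac} over $[0,n]^m$ converges almost surely and boundedly to $\det[\Omega_k(z_i)]$. By stationarity, the expectation of this average is the Vandermonde determinant times $\E\prod_iW(z_i)$. \qed

\begin{remark}
Suppose that $b_0$ is independent of the other entries. Then \eqref{det} with $m=2$ reads
\[
\operatorname{Cov}\bigl(W(z_1),W(z_2)\bigr)=\Var(b_0)\,\frac{\Omega_1(z_1)-\Omega_1(z_2)}{z_1-z_2}.
\]
The coefficient of $(z_1z_2)^{-1}$ gives $\Var(a_0^2+a_{-1}^2)=\Var(b_0)\,\E(a_0^2+a_{-1}^2)$. For the thermal law, which is a limit of laws satisfying \eqref{det}, both sides equal $2p$.
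\end{remark}

\subsection{Polynomial observables}
The root variable does not determine $L$, since it contains only the sum $M_++M_-$. We recover the difference from the variables
\begin{equation}\label{defv}
v_l:=\partial_1u_l=a_0(L^l)_{10}-a_{-1}(L^l)_{-1,0},\qquad l\ge1 .
\end{equation}
By \eqref{dg}, their generating series $U=\sum_lv_lz^{-l-1}$ equals $gH$. Let $\R[u,v]$ be the ring of polynomials in the $u_l$ and $v_l$, $l\ge1$.

\begin{lemma}\label{reduction}
Every $F\in\R[u,v]$ can be written as $F_0+\sum_k\partial_kF_k$, with $F_0\in\R[u]$ and finitely many $F_k\in\R[u,v]$.
\end{lemma}

\begin{proof}
Give $u_l$ weight $l$ and $v_l$ weight $l+1$. Formula \eqref{dg} says that
\[
\partial(w)g(z)=\frac{g(w)U(z)-g(z)U(w)}{w-z}.
\]
Comparing coefficients gives
\begin{equation}\label{du}
\partial_ku_l=v_{k+l-1}+\sum_{i=1}^{k+l-2}c_{k,l,i}\,u_i\,v_{k+l-1-i}
\end{equation}
with numerical constants $c_{k,l,i}$. By \eqref{dH},
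\[
\partial_1U=\tfrac12WU^2-\tfrac12W+g\,\bigl(\tfrac12(z-u_1)^2-u_2+u_1^2\bigr).
\]
The coefficients of $g$ and $W$ lie in $\R[u]$. So $\partial_1v_l$ is a combination of monomials of weight $l+2$, each with zero or two factors $v$. Applying $\partial_1$ to \eqref{du}, we see that $\partial_kv_l$ is a combination of monomials of weight $k+l+1$, again with zero or two factors $v$.

There are finitely many monomials of a given weight. Call one \emph{simpler} than another in each of the following cases:
\begin{enumerate}
\item it has fewer factors $v$;
\item it has as many factors $v$, and more factors $u$;
\item it has as many factors of both kinds, and the indices of its factors $v$ have a larger sum.
\end{enumerate}
Let $F=v_lF'$ be a monomial, and expand $\partial_l(u_1F')$. All terms have the weight of $F$. Replacing a factor $u_1$ by the first term of \eqref{du} gives $F$, and this happens at least once. Replacing a factor $u_i$ with $i>1$ by that term gives a monomial in case (3). The other terms of \eqref{du} give case (2). Differentiating a factor $v$ gives case (1) or (2).

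Thus $\partial_l(u_1F')$ is a positive multiple of $F$ plus a combination of simpler monomials. The lemma follows by induction.
\end{proof}

\begin{corollary}\label{universal}
For each $F\in\R[u,v]$, the mean $\E F$ is a polynomial in the Laurent coefficients at infinity of $\Omega_1,\Omega_2,\dots$. The polynomial is the same for all ergodic completely stationary laws.
\end{corollary}

\begin{proof}
Stationarity gives $\E\,\partial_kF_k=0$, so by Lemma \ref{reduction} we may assume that $F\in\R[u]$. The coefficient of $z^{1-l}$ in $W=1/g$ is $-u_l$ plus a polynomial in $u_1,\dots,u_{l-1}$. So these coefficients generate $\R[u]$, and every monomial in them is a Laurent coefficient of some $\prod_iW(z_i)$.

Multiply \eqref{det} by its denominator and expand at infinity. The exponents are bounded above, so each homogeneous component is a Laurent polynomial. We can therefore divide by the Vandermonde determinant one degree at a time.
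\end{proof}

\section{Converse direction: the conserved densities determine the law}

We first show that $(\rho,\nu)$ determines the functions $\Omega_k$. A function will be called subharmonic if it agrees almost everywhere with a subharmonic function. This property is preserved by limits in $L^1_\loc$.

\begin{lemma}\label{currents}
Consider an ergodic completely stationary law, and let $k\ge1$.
\begin{enumerate}
\item[(i)] There is a finite signed measure $\kappa_k$ on $\R$ such that
\begin{equation}\label{cauchy}
\Omega_k(z)=z^k-\int\lambda^k\rho(d\lambda)-\int\frac{\kappa_k(d\lambda)}{z-\lambda}.
\end{equation}
Each moment of $|\kappa_k|$ is bounded in terms of finitely many moments of $\rho$.
\item[(ii)] For every $\xi\in\R$, the function $|\re\Omega_k-\xi\gamma|$ is subharmonic on $\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The spectral theorem for the two half-lines gives $M_++M_-=\int\kappa(d\lambda)/(z-\lambda)$ with a finite positive measure $\kappa$. Since $W=z-u_1-M_+-M_-$, the moments of $\kappa$ lie in $\R[u]$. From $P_k=z^kg-u_k/z+O(z^{-2})$ we get $P_kW=z^k-u_k+O(1/z)$. Separating the polynomial part, we obtain
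\[
P_k(z)W(z)=z^k-u_k-\int\frac{P_k(\lambda)\,\kappa(d\lambda)}{z-\lambda}.
\]
Put $\kappa_k=\E[P_k\kappa]$. The integral $\int\lambda^{2n}(1+P_k^2)\,d\kappa$ lies in $\R[u]$ and dominates $\int\lambda^{2n}|P_k|\,d\kappa$. Since $\E u_l^{2n}\le\int\lambda^{2nl}d\rho$, the moment bounds follow.

(ii) Fix $\tau\in\R$, and let $e$ consist of a unit shift and time $\tau$ of the $k$th flow. For solutions of $L\psi=z\psi$, let $A_n(z)$ be the matrix taking $(\psi(0),a_0\psi(1))$ at time $0$ to $(\psi(n),a_n\psi(n+1))$ at time $n\tau$. It has determinant one, by (T2), and it is a product of $n$ identically distributed factors.

By \eqref{Bpsi} at the sites $0$ and $1$, the vector $(\psi(0),a_0\psi(1))$ obeys a linear differential equation whose coefficients are polynomials in $z$ and the entries of $L$. So $A_n$ is entire in $z$. The unit shift contributes a matrix of norm at most $C/a_0$, locally uniformly in $z$. Since $\E|r_0|<\infty$, the functions
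\[
f_n(z)=\tfrac2n\,\E\log\|A_n(z)\|
\]
are subharmonic, and $0\le f_n\le f_1$ with $f_1$ locally bounded.

For $z\notin\R$, the solutions $\psi_\pm$ give the vectors
\[
\psi_-(x)\,(1,\Psi^-_x)\qquad\text{and}\qquad\psi_+(x)\,(1,\Psi^-_x-W_x).
\]
The matrix with columns $(1,\Psi^-_x)$ and $(1,\Psi^-_x-W_x)$ is bounded, and so is its inverse. The product $W_x\psi_-(x)\psi_+(x)$ is constant in space and time. Hence
\[
2\log\|A_n(z)\|=|\re\beta(ne,L)|+O(1).
\]
By Lemma \ref{lln}, $f_n\to|\gamma+\tau\re\Omega_k|$ off the real axis, and therefore in $L^1_\loc(\C)$. This proves (ii) for $\xi\ne0$, and the case $\xi=0$ follows by a limit.
\end{proof}

Property (ii) implies a comparison principle. Recall that a nonnegative subharmonic function $f$ is locally bounded and lies in $H^1_\loc$. It satisfies $\int\nabla f\cdot\nabla\phi\le0$ for all compactly supported $\phi\in H^1$ with $\phi\geq0$.

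\begin{lemma}\label{comparison}
Let $\gamma$ be subharmonic on $\C$ and positive almost everywhere. Let $j,j'\in H^1_\loc(\C)$ be real, and suppose that $|j-\xi\gamma|$ and $|j'-\xi\gamma|$ are subharmonic for all $\xi\in\R$. Then $|j-j'|$ is subharmonic.
\end{lemma}

\begin{proof}
A test function will be a bounded, nonnegative, compactly supported element of $H^1$. For $A\in H^1_\loc$ consider the property
\begin{equation}\label{star}
\int\nabla A\cdot\nabla\phi\le0\quad\text{for every test function $\phi$ vanishing a.e.\ on }\{A\le0\}.
\end{equation}
If $|A|$ is subharmonic, then $A$ and $-A$ satisfy \eqref{star}, because $\nabla\phi=0$ almost everywhere on $\{\phi=0\}$. In turn, \eqref{star} implies that $A_+$ is subharmonic. To see this, take $\phi=\zeta\min(A_+/\delta,1)$ with $0\le\zeta\in C_c^\infty$, discard the nonnegative term containing $|\nabla A|^2$, and let $\delta\to0$.

It follows that $(\pm j-\xi\gamma)_+$ and $(\pm j'-\xi\gamma)_+$ are subharmonic. As $\xi\to\infty$ they decrease to zero in $L^1_\loc$, and hence locally uniformly by the sub-mean value inequality. Fix a disc $D$ and $\varepsilon>0$. There is $\xi_0>0$ such that
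\[
|j|,\,|j'|\le\xi_0\gamma+\varepsilon/4\qquad\text{on }D.
\]
So $\gamma\ge\varepsilon/(4\xi_0)$ on $D\cap\{j-j'>\varepsilon\}$. On this set the triple $(j,j',\gamma)$ takes its values in a compact subset of $\{(p,p',q):p>p',\ q>0\}$. Cover that subset by finitely many of the open sets $\{p>\xi q>p'\}$, and let $(\chi_\xi)$ be a subordinate smooth partition of unity on it.

Let $\phi$ be a test function supported in $D$ and vanishing on $\{j-j'\le\varepsilon\}$. It is the sum of the test functions $\phi_\xi=\phi\,\chi_\xi(j,j',\gamma)$. Each $\phi_\xi$ vanishes on $\{j-\xi\gamma\le0\}$ and on $\{\xi\gamma-j'\le0\}$. By \eqref{star},
\[
\int\nabla(j-j')\cdot\nabla\phi_\xi=\int\nabla(j-\xi\gamma)\cdot\nabla\phi_\xi+\int\nabla(\xi\gamma-j')\cdot\nabla\phi_\xi\le0 .
\]
Summing over $\xi$, we see that $j-j'-\varepsilon$ satisfies \eqref{star} in $D$. So $(j-j'-\varepsilon)_+$ is subharmonic in $D$. Let $\varepsilon\to0$, and add the same statement with $j$ and $j'$ exchanged.
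\end{proof}

The last ingredient lets us pass from moments to laws.

\begin{lemma}\label{determinacy}
A regular law is determined, among regular laws, by the means $\E F$, $F\in\R[u,v]$.
\end{lemma}

\begin{proof}
By stationarity, $\sum 1/a_x$ diverges almost surely in both directions. So $L$ is essentially self-adjoint, by Carleman's criterion. Let $\sigma_{xy}$ be its spectral measures, and put
\[
\sigma=\sigma_{00},\qquad \sigma'=a_0\sigma_{10}-a_{-1}\sigma_{-1,0}.
\]
The moments of $\sigma$ are the $u_l$. Those of $\sigma'$ are $v_0=0$ and the $v_l$ of \eqref{defv}.

We have $2|\sigma_{xy}|\le\sigma_{xx}+\sigma_{yy}$, and $\E\sigma_{xx}=\rho$ has an exponential moment. By the inequalities of Jensen and H\"older, the signed measure $\E[\sigma^{\otimes n}\otimes\sigma'^{\otimes m}]$ on $\R^{n+m}$ has an exponential moment. It is therefore determined by its moments, which are among the given means. This determines all joint moments of the variables $\int f\,d\sigma$ and $\int f\,d\sigma'$ for bounded continuous $f$. These variables are bounded by multiples of $1+a_0+a_{-1}$, so their moments determine their joint law. Hence the law of $(u,v)$ is determined.

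Finally, $(u,v)$ determines $b_0=u_1$ and the formal series $W=1/g$, $H=UW$ and $M_\pm=\frac12(z-b_0-W\pm H)$. Since all $a_x$ are positive, the continued fractions \eqref{rec} recover every entry of $L$ from $M_\pm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charact}]
Let $\mu_n$ be ergodic completely stationary laws with parameters $(\rho_n,\nu_n)\to(\rho,\nu)$. Since $\rho$ is determined by its moments, $\rho_n\to\rho$ weakly. So the functions $\gamma_n$ of \eqref{gamma} converge in $L^1_\loc$ to the function $\gamma$ defined by $(\rho,\nu)$. This function is subharmonic and nonnegative. It is harmonic and nonconstant in each half-plane, and hence positive there.

Fix $k$. By Lemma \ref{currents}(i), along a subsequence the measures $\kappa_k$ of $\mu_n$ converge weakly, together with all their moments, to a finite signed measure $\kappa$. Let $j$ be the real part of \eqref{cauchy} formed with $\rho$ and $\kappa$. The functions $\re\Omega_k$ converge to $j$ off the real axis and are bounded in $L^{3/2}_\loc$. So they converge in $L^1_\loc$, and $|j-\xi\gamma|$ is subharmonic for every $\xi$.

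In particular $|j|\in H^1_\loc$. The function $j$ is smooth off the real axis, $|\nabla j|=|\nabla|j||$ almost everywhere, and $j(\bar z)=j(z)$. By even reflection, $j\in H^1_\loc(\C)$.

Let $\kappa'$ and $j'$ arise in the same way from any subsequence of any sequence of laws with the same limiting parameters. By Lemma \ref{comparison}, $|j-j'|$ is subharmonic. But $j'-j$ is the real part of the Cauchy transform of $\kappa-\kappa'$. So the mean of $|j-j'|$ over any disc of radius $R$ is $O(1/R)$. Letting $R\to\infty$ in the sub-mean value inequality gives $j=j'$. The Cauchy transform is then constant in each half-plane, hence zero, and $\kappa=\kappa'$.

Thus all Laurent coefficients of each $\Omega_k$ converge along the full sequence, to limits depending only on $(\rho,\nu)$. By Corollary \ref{universal}, the same holds for $\int F\,d\mu_n$ for every $F\in\R[u,v]$.

Under $\mu_n$, all moments of $a_0$ and $b_0$ are bounded. So is $\E|r_0|$, because
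\begin{equation}\label{rbound}
|r_0|\le r_0+2a_0^2 .
\end{equation}
Hence the sequence is tight in $\cX$, and polynomials in the entries are uniformly integrable. Every limit point is shift invariant, has $\E|r_0|<\infty$ and has density of states $\rho$. So it is regular, and Lemma \ref{determinacy} shows that it is unique and depends only on $(\rho,\nu)$. We call it $\GGE(\rho,\nu)$. By Fatou's lemma applied to $r_0+a_0^2\ge0$, its stretch is at most $\nu$.

A constant sequence gives the assertion about ergodic laws. For a general completely stationary law, take the ergodic decomposition for the countable group generated by the shift and the flows at rational times. The components are invariant under all flows, by continuity in time.
\end{proof}

\section{Generalized Gibbs ensembles as limits of periodic chains}

For a law $Q$ on the $N$-periodic configurations, identified with $\R^{2N}$, put $\overline Q=\int\mu_L\,Q(dL)$.

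\begin{lemma}\label{ring}
\leavevmode
\begin{enumerate}
\item[(i)] If $Q$ is absolutely continuous, then its image under \eqref{toda} at time $t$ converges weakly to $\overline Q$ as $t\to\infty$.
\item[(ii)] Suppose that the conserved densities under $Q_N$ converge in probability to those given by $(\rho,\nu)$, where $\rho$ has an exponential moment. Then $(\rho,\nu)$ is admissible, and $\overline Q_N\to\GGE(\rho,\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $L(t)$ solves \eqref{toda}, so does $cL(ct)$ for $c>0$. As $c\to1$, the law of $cL(0)$ tends to $Q$ in total variation. Let $F$ be bounded and continuous. Since each torus is compact, $\sup_t|F(cL(t))-F(L(t))|\to0$ as $c\to1$. Hence
\[
\E F(L(t))=\E\,\frac1\varepsilon\int_1^{1+\varepsilon}F(L(ct))\,dc+o(1)\qquad\text{as }\varepsilon\to0,
\]
uniformly in $t$. For fixed $\varepsilon$, (T4) shows that the inner average tends almost surely to $\int F\,d\mu_{L(0)}$ as $t\to\infty$.

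(ii) Sample from all $Q_N$ on one probability space. Every subsequence has a further subsequence along which all conserved densities converge almost surely. Apply Theorem \ref{charact} and bounded convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thermal} (i) and (ii)]
By the ergodic theorem, the conserved densities of $L_N(0)$ converge almost surely to those of $\mu$. The terms created by closing the ring are negligible, since the entries $a_x,b_x$ with $1\le x\le N$ are almost surely $O(\log N)$. So $(\rho,\nu)$ is admissible, and $\mu_{L_N(0)}\to\GGE(\rho,\nu)$ almost surely. Now (T4) and Lemma \ref{ring} give both limits in (i).

The flow \eqref{toda} preserves Lebesgue measure, so it preserves every ensemble $Q_N$. By Lemma \ref{ring}(i), $Q_N=\overline Q_N$. Lemma \ref{ring}(ii) then gives (ii).
\end{proof}

For the last part we use three standard properties of differential entropy. It is subadditive. It is upper semicontinuous along weakly convergent sequences with bounded first moments. This follows from the lower semicontinuity of relative entropy with respect to the density proportional to $\prod_ie^{-|y_i|^{1/2}}$. Finally, for independent vectors $X,Y$ in $\R^d$ it satisfies the entropy power inequality \cite{CT}
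\[
e^{2\Ent(X+Y)/d}\ge e^{2\Ent(X)/d}+e^{2\Ent(Y)/d}.
\]

\begin{lemma}\label{entropy}
Let $\mu'$ be a regular law with parameters $(\rho,\nu')$ and $s(\mu')>-\infty$, and let $\nu\ge\nu'$. Then $(\rho,\nu)$ is admissible and $s(\GGE(\rho,\nu))\ge s(\mu')$. The inequality is strict if $\nu>\nu'$.
\end{lemma}

\begin{proof}
Let $Q_N$ be absolutely continuous laws as in Lemma \ref{ring}(ii). Assume that the expected conserved densities of $r_0$ and $u_2$ are bounded above. By \eqref{rbound}, first moments stay bounded along the flow, and the one-site first moments of $\overline Q_N$ are bounded in $N$. The flow preserves entropy, so Lemma \ref{ring}(i) gives $\Ent(\overline Q_N)\ge\Ent(Q_N)$. Splitting the ring into blocks of a fixed length, and using subadditivity and upper semicontinuity, we get
\begin{equation}\label{usc}
s(\GGE(\rho,\nu))\ge\limsup_{N\to\infty}N^{-1}\Ent(Q_N).
\end{equation}

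Take $N=n^2$, and let $Q'_N$ be the law of $n$ independent blocks of $n$ consecutive sites sampled from $\mu'$. Then $\Ent(Q'_N)\ge Ns(\mu')$. The block averages are uniformly integrable. So by the law of large numbers, the conserved densities converge in probability to those of $\mu'$. If $\nu=\nu'$, \eqref{usc} finishes the proof.

Now let $\nu-\nu'=2\delta>0$. Sample from $Q'_N$ and discard $r_N$, which lowers the entropy by at most a constant. What remains is an $N\times N$ Jacobi matrix $J$. Let $\chi$ be its characteristic polynomial, let $\lambda_1<\dots<\lambda_N$ be its eigenvalues, and let $\pi_i$ be the squared first coordinates of its unit eigenvectors. Put $i_0=\lceil N/2\rceil$ and $\phi_i=\log(\pi_i/\pi_{i_0})$ for $i\ne i_0$. The map $J\mapsto(\lambda,\phi)$ is a bijection onto $\{\lambda_1<\dots<\lambda_N\}\times\R^{N-1}$, and it carries $dr\,db$ to $d\lambda\,d\phi$ \cite{Moser,DE}.

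The product of the first and last coordinates of the $i$th eigenvector is $a_1\cdots a_{N-1}/\chi'(\lambda_i)$. So the total stretch $S=\sum_{x<N}r_x$ satisfies
\begin{equation}\label{stretch}
e^{S}=\Bigl(\sum_i\pi_i\Bigr)\Bigl(\sum_i\frac1{\pi_i\,\chi'(\lambda_i)^2}\Bigr).
\end{equation}
In particular,
\[
0\le-\log\pi_i\le S+2\sum_l\bigl(|\lambda_i|+|\lambda_l|\bigr).
\]
Since $|\lambda_{i_0}|\le\frac2N\sum_l|\lambda_l|$, it follows that $\sum_i\E|\phi_i|=O(N^2)$. By subadditivity, $\Ent(\phi\mid\lambda)\le(N-1)\log(CN)$ for some constant $C$.

Add to the $\phi_i$ independent variables, uniform on $[0,\delta N]$, and keep $\lambda$ fixed. Apply the entropy power inequality conditionally on $\lambda$, and then Jensen's inequality for the convex function $y\mapsto\log(e^y+\delta^2N^2)$. The entropy increases by at least
\[
\tfrac12(N-1)\log(1+\delta^2/C^2).
\]
The right-hand side of \eqref{stretch} is homogeneous of degree zero in $\pi$, so the new total stretch satisfies $S'\le S+\delta N$. Hence $S'<N\nu$ with probability tending to one.

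Close the ring with $r_N=(N\nu-S')_++\zeta$, where $\zeta$ is independent and uniform on $[0,1]$. This does not change the entropy. Let $Q_N$ be the resulting law. Its stretch density tends to $\nu$ in probability and has expectation bounded above. The eigenvalues of $J$ have not changed, $\|J\|=O(\log N)$ in probability, and the added bond has $a_N\le1$. So the other conserved densities still converge to the moments of $\rho$, and the expected density of $u_2$ is bounded. Now \eqref{usc} gives
\[
s(\GGE(\rho,\nu))\ge s(\mu')+\tfrac12\log(1+\delta^2/C^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thermal} (iii)]
By Lemma \ref{entropy}, the specific entropy of $\GGE(\rho,\nu)$ is at least that of every regular law with parameters $(\rho,\nu)$. In particular it is finite. The proof of Theorem \ref{charact} shows that $\GGE(\rho,\nu)$ has parameters $(\rho,\nu')$ for some $\nu'\le\nu$. If $\nu'<\nu$, then Lemma \ref{entropy} with $\mu'=\GGE(\rho,\nu)$ gives $s(\mu')>s(\mu')$. Hence $\nu'=\nu$.
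\end{proof}

\end{document}
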